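\documentclass[12pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Per}{Per}

\title[Doubling and volume up to a constant factor]{On Doubling and Volume:\\ Freiman's Conjecture up to a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Freiman predicts the largest volume of a set of $k$ integers whose sumset has $T$ elements. Freiman and Serra verified it for a class of sets called chains. We prove it up to an absolute constant factor for all sets, in the whole range of $k$ and $T$. Our bound decreases exponentially with the dimension, so the conjectured inequality itself holds once the dimension exceeds an absolute constant. We also obtain a structure theorem for the sets whose volume is within a constant factor of the maximum.
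\end{abstract}

\maketitle

\section{Introduction}

The basic description of the finite sets $A$ of integers with a small sumset $2A=A+A$ is due to Freiman \cite{F73} and Ruzsa \cite{R94}.

\begin{theorem}[Freiman--Ruzsa]
If $|2A|\le K|A|$, then $A$ lies in a multidimensional arithmetic progression $P$ whose rank and relative size $|P|/|A|$ are bounded in terms of $K$.
\end{theorem}

After the work of Bilu \cite{B99} and Chang \cite{C02}, the bound for $|P|/|A|$ was reduced to $\exp(K^{1+o(1)})$ by Schoen \cite{S11} and to $\exp(K\log^{O(1)}K)$ by Sanders \cite{S12}. Freiman has proposed a much finer statement, which is formulated in terms of volume.

Two sets are {\it $F$--isomorphic} if some bijection between them preserves, in both directions, all relations of the form $x+y=z+w$. The {\it dimension} $\dim(A)$ is the largest $d$ such that $A$ has an $F$--isomorphic copy in $\Z^d$ which lies in no hyperplane. The {\it volume} $\vol(A)$ is the least number of lattice points in the convex hull of such a copy. When $d=1$, this is the number of terms of the shortest arithmetic progression containing $A$. Let $\vol(k,T)$ be the largest volume of a set of integers with $|A|=k$ and $|2A|=T$. The sets which attain it are called {\it extremal}.

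For $k\ge4$, each $T\in[2k-1,\binom k2+2]$ has a unique expression
\begin{equation}\label{eq:T}
T=ck-\binom{c+1}2+b+2
\end{equation}
with $2\le c\le k-2$ and $1\le b\le k-c-1$, or with $(c,b)=(2,0)$. Put
$$
\mu(k,T)=2^{c-2}(k-c+b+1).
$$

\begin{conjecture}[Freiman \cite{F14}]\label{conj}
$\vol(k,T)=\mu(k,T)+1$.
\end{conjecture}

The lower bound is given by $1$--dimensional examples \cite{F14,FS}. For $1$--dimensional sets, the upper bound was proved by Freiman \cite{F73} for $T\le 3k-3$, and by Jin \cite{J07} for large $k$ and $T\le(3+\epsilon)k$, with $\epsilon$ a small constant. There are qualitative structure theorems for doubling below $4$ \cite{EGM} and slightly above $4$ \cite{JM}. Freiman and Serra \cite{FS} proved the conjecture, for all $c$, within the class of {\it chains}. These sets are built from a three--term progression by adding one end point at a time, each intermediate set being $1$--dimensional and subject to a maximality condition on its volume. Unions of three segments were treated by Freiman, Serra and Spiegel \cite{FSS}.

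Our main result assumes no structure on $A$, and loses only a constant factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $A$ be a set of $k\ge4$ integers with $T=|2A|\le\binom k2+2$ and $d=\dim(A)$. Then
$$
\vol(A)\le C\,2^{-d}\mu(k,T)+d.
$$
Moreover, if $\vol(A)\ge\varepsilon2^{-d}\mu(k,T)+d$ for some $\varepsilon>0$, then $A$ is covered by $c+O_\varepsilon(1)$ translates of a progression of rank $O_\varepsilon(1)$ and size $O_\varepsilon(k-c)$, where $c$ is given by \eqref{eq:T}.
\end{theorem}

For instance, a $1$--dimensional set with $|2A|\le K|A|$ and $|A|\ge K^2$ lies in an arithmetic progression with $O(2^K|A|)$ terms. The second statement is a counterpart for arbitrary sets of the description of chains in \cite{FS}, where a chain consists of a set $B$ with $|2B|\le3|B|-4$ and about $c$ further points.

Since $\vol(A)\ge k\ge d+1$, we have $\vol(A)\le(d+1)(\vol(A)-d)$. Theorem \ref{thm:main} therefore gives $\vol(A)\le C(d+1)2^{-d}\mu(k,T)$, and its second part applies with $\varepsilon=1$ whenever $\vol(A)\ge\mu(k,T)$.

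\begin{corollary}\label{cor:main}
For all $k\ge4$ and $2k-1\le T\le\binom k2+2$,
$$
\mu(k,T)+1\le\vol(k,T)\le C\mu(k,T).
$$
There is an absolute constant $d_0$ such that the conjectured inequality $\vol(A)\le\mu(k,T)+1$ holds whenever $\dim(A)\ge d_0$. Every extremal set has dimension less than $d_0$, and is covered by $c+O(1)$ translates of a progression of rank $O(1)$ and size $O(k-c)$.
\end{corollary}

We do not obtain the sharp constant, so Conjecture \ref{conj} itself is not proved here.

Section \ref{sec:pre} restates the problem in terms of lattice polytopes and lists the results we quote. In Section \ref{sec:rel} we use mixed volumes to measure the effect of imposing additive relations, and we reduce the theorem to the case in which $k-c$ is comparable with $k$. That case occupies Section \ref{sec:frames}. There we introduce partitions of $A$, called frames, which give the desired bound up to a factor $2^{O(t)}$, and we develop the tools to decrease $t$. Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}, and Section \ref{sec:final} contains some final remarks.

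\section{Notation and preliminary results}\label{sec:pre}

We work with finite nonempty subsets of a group $G\cong\Z^m$, ordered lexicographically. A {\it progression} of rank $h$ and size $N_1\cdots N_h$ is a set $\{x_0+\sum_{i=1}^hn_ix_i:0\le n_i<N_i\}$. It is {\it proper} if its cardinality equals its size. We write
$$
\Delta(X,Y)=|X+Y|-|X|-|Y|+1\ge0.
$$
We need the $(3k-4)$--Theorem for two summands \cite{LS,St}. It extends from $\Z$ to $G$ by means of a homomorphism $G\to\Z$ which is injective on a large box.

\begin{theorem}[Lev--Smeliansky, Stanchescu]\label{thm:3k4}
Let $|X|,|Y|\ge2$ and $\Delta=\Delta(X,Y)$. If $\Delta=0$ or $\Delta\le\min\{|X|,|Y|\}-3$, then $X$ and $Y$ lie in arithmetic progressions with a common difference and with at most $|X|+\Delta$ and $|Y|+\Delta$ terms.
\end{theorem}

\begin{theorem}[Sanders {\cite[Theorem 1.1]{S12}}]\label{thm:sanders}
If $|2B|\le\kappa|B|$ and $\kappa\ge3$, then $2B-2B$ contains a proper progression of rank at most $\Lambda$ and size at least $2^{-\Lambda}|B|$, where $\Lambda=(\log\kappa)^{O(1)}$.
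\end{theorem}

We also use two standard facts, see \cite{TV}. By the Pl\"unnecke--Ruzsa inequality, $|B+X|\le\kappa|B|$ implies $|mX-nX|\le\kappa^{m+n}|B|$. By Ruzsa's covering lemma, $X$ is covered by at most $|X+Y|/|Y|$ translates of $Y-Y$.

Let $(e_a)_{a\in A}$ be the standard basis of $\R^A$, and let $\R^A_0$ be the space of vectors with coordinate sum zero. A {\it pair} is a multiset $p=\{a,a'\}$ of two elements of $A$, and we put $\chi_p=e_a+e_{a'}$. Distinct pairs with the same sum are disjoint. For two such pairs, the vector $\chi_p-\chi_{p'}$ is called a {\it relation}. Let $L_A$ be the span of the relations. By a theorem of Konyagin and Lev \cite{KL},
$$
\dim L_A=|A|-1-\dim(A).
$$
The image $A^*$ of the basis $(e_a)$ in $\Z^A/(L_A\cap\Z^A)$ is $F$--isomorphic to $A$, and is mapped onto $A$ by a group homomorphism. It is {\it universal}, by which we mean that all its affine dependencies lie in the span of its relations.

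The letters $L,L',L''$ will denote subspaces of $\R^A_0$ spanned by integer vectors. Let $P_L$ be the convex hull of the images of the $e_a$ in $\R^A/L$. Its affine hull is parallel to $E_L=\R^A_0/L$. The images in $E_L$ of integer vectors are the {\it lattice vectors}, and we normalize Lebesgue measure so that they have covolume $1$. Define
$$
V(L)=(\dim E_L)!\,\Leb(P_L),\qquad\delta(L)=2^{-\dim L}V(L),\qquad\delta(A)=\delta(L_A).
$$
Note that $V(0)=1$. If $A'\subset A$, then $V(L_{A'})$ has the same value in $\R^{A'}$ and in $\R^A$, because one polytope is an iterated lattice pyramid over the other. A lattice $d$--polytope $P$ has at most $d!\Leb(P)+d$ lattice points (Blichfeldt's inequality; triangulate $P$ using all of them). Applying this to $A^*$ gives
\begin{equation}\label{eq:blich}
\vol(A)\le2^{k-1-d}\delta(A)+d,\qquad k=|A|,\ d=\dim(A).
\end{equation}

Let $\mathcal Z(A)$ be the space of real functions $z$ on the pairs such that $\sum_pz_p\chi_p=0$ and $z$ sums to zero over the pairs with any given sum. Its dimension is the {\it excess}
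\begin{equation}\label{eq:x}
x(A)=\binom{k+1}2-|2A|-\dim L_A.
\end{equation}
Finally, put
$$
r(A)=\sqrt{2x(A)},\qquad g(r)=(r+2)2^{-r},\qquad\Phi(A)=\frac{\delta(A)}{g(r(A))}.
$$
The function $g$ is decreasing for $r\ge0$. The first part of Theorem \ref{thm:main} will follow from the boundedness of $\Phi$.

\section{Adding relations}\label{sec:rel}

Fix $L$ and write $P=P_L$. For $\xi_1,\dots,\xi_N\in E_L$ we consider the ratio of mixed volumes
$$
[\xi_1,\dots,\xi_N]=\frac{MV([0,\xi_1],\dots,[0,\xi_N],P,\dots,P)}{MV(P,\dots,P)}.
$$
The monotonicity and multilinearity of mixed volumes and the projection formula (see \cite[Sections 5.1 and 5.3]{Sch}) give the following properties.
\begin{enumerate}
\item[(a)] The bracket is a seminorm in each argument. It is at most $1$ if all the $\xi_i$ lie in $P-P$.
\item[(b)] It depends only on $\xi_1\wedge\dots\wedge\xi_N$, and it vanishes if this product does.
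\item[(c)] Let the $\xi_i$ be lattice vectors forming a basis of $L'/L$, and let $\iota$ be the index of the group they generate in the lattice of $L'/L$. Then the bracket equals $\iota V(L')/V(L)$.
\end{enumerate}

A relation is the sum of two vectors of $P-P$. Hence (a) and (c) give a form of B\'ezout's inequality.

\begin{lemma}\label{lem:bezout}
If $L'$ is spanned by $L$ and some relations, then $\delta(L')\le\delta(L)$. In particular, $\delta(A)\le\delta(L)$ for every $L\subset L_A$, and $\delta(A)\le\delta(A')\le1$ for every $A'\subset A$.
\end{lemma}

The next two lemmas describe situations in which this can be improved.

\begin{lemma}\label{lem:bilinear}
Let $Z\subset E_L$ be a subspace of dimension at most $h$. Suppose that $L'/L$ is spanned by $N$ lattice vectors, each of the form $u+z_1+z_2+z_3$ with $u\in P-P$ and $z_i\in Z\cap(P-P)$. Then
$$
V(L')\le V(L)\min\{2^{N/2+3h},\,(3N+1)^h\}.
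$$
\end{lemma}

\begin{proof}
Choose a basis among the given vectors and expand its bracket by (a). The terms with more than $h$ entries $z_i$ vanish, and the others are at most $1$. Hence $V(L')/V(L)\le\sum_{j\le h}\binom Nj3^j$. This sum is at most $(3N+1)^h$, and it is also at most $8^h(1+3/8)^N\le2^{N/2+3h}$.
\end{proof}

A pair $p$ is {\it active} if $z_p\ne0$ for some $z\in\mathcal Z(A)$. An active pair has the same sum as some other active pair.

\begin{lemma}\label{lem:active}
If $\{a,b\}$ is an active pair and $A'=A\setminus\{a,b\}$, then $\delta(A)\le\frac{23}{24}\,\delta(A')$.
\end{lemma}

\begin{proof}
For each element of $2A$ choose one pair with that sum, its {\it root}, taking it inside $A'$ whenever possible. The pair $\{a,b\}$ is not a root. For each pair $p$ which is not a root, let $\xi_p=\chi_p-\chi_{p'}$, where $p'$ is the root with the same sum. If $p\subset A'$ then $\xi_p\in L_{A'}$.

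Since $\{a,b\}$ is active, $\xi_0=\xi_{\{a,b\}}$ occurs in a linear dependency among the $\xi_p$. Hence it belongs to a minimal family $\mathcal C$ of vectors $\xi_p$ which is dependent modulo $L_{A'}$. Write the dependency as $\sum_{\xi_p\in\mathcal C}n_p\xi_p\in L_{A'}$, with nonzero integers $n_p$ having no common factor. Let $L''$ be spanned by $L_{A'}$ and $\mathcal C$. By Lemma \ref{lem:bezout}, it suffices to bound $\delta(L'')$.

If some $|n_p|\ge2$, apply (c) to the basis $\mathcal C\setminus\{\xi_p\}$ of $L''/L_{A'}$. The index is at least $2$, so $\delta(L'')\le\delta(A')/2$.

Otherwise we may change the signs of the vectors other than $\xi_0$ so that the sum of $\mathcal C$ lies in $L_{A'}$. The coordinates $a$ and $b$ of this sum vanish, and the pair $\{a,b\}$ occurs only in $\xi_0$. Therefore, even if $a=b$, the family contains three distinct members
$$
\xi_0=e_a+e_b-\chi_0,\qquad\xi_1=\chi_1-e_a-e_{a'},\qquad\xi_2=\chi_2-e_b-e_{b'},
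$$
where each $\chi_i$ is the vector of a pair. Let $L$ be spanned by $L_{A'}$ and the remaining members. Modulo $L$ we have $\xi_0+\xi_1+\xi_2=0$, and $\xi_1,\xi_2$ form a basis of $L''/L$.

We identify each element of $A$ with its image in $P=P_L$. The points $m_i=\chi_i/2$ and $q=(a'+b')/2$ lie in $P$ and satisfy $m_1+m_2=m_0+q$. Put $y_i=m_i-q$ and $w=(b'-a')/2$, so that $y_0=y_1+y_2$, $a'=q-w$ and $b'=q+w$. Expanding in $y_1,y_2,w$, one checks that
\begin{align*}
3(m_1-a')\wedge(m_2-b')={}&(m_1-a')\wedge(m_0-b')+(m_0-a')\wedge(m_2-b')\\
&+\tfrac12(m_1-m_2)\wedge(m_0-q).
\end{align*}
All these vectors lie in a space of dimension at most $3$, in which any two $2$--vectors have a common factor. By (a) and (b), the bracket is therefore subadditive on the $2$--vectors of this space. It follows that $[m_1-a',m_2-b']\le5/6$.

Since $\xi_1=(m_1-a)+(m_1-a')$ and $\xi_2=(m_2-b)+(m_2-b')$, we get $[\xi_1,\xi_2]\le3+5/6$. Thus $\delta(L'')\le\frac{23}{24}\delta(L)\le\frac{23}{24}\delta(A')$.
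\end{proof}

These two lemmas allow us to pass to a subset whose excess is quadratic in its cardinality.

\begin{lemma}\label{lem:reduction}
Suppose that $\Phi(A)\ge\varepsilon$. There are a subset $A'\subset A$ and an integer $j\ge0$ such that
$$
r(A)-j/50\le r(A')\le r(A),\qquad\Phi(A')\ge1.02^j\,\Phi(A),
$$
and either $r(A')\le10^4$ or $|A'|=O_\varepsilon(r(A'))$.
\end{lemma}

\begin{proof}
We remove elements successively, writing $r$ for the value of $r(\cdot)$ on the current set. An element is {\it heavy} if it lies in more than $r/200$ active pairs. If some active pair has no heavy element, remove its elements. The new space $\mathcal Z$ consists of the functions of the old one which vanish on at most $r/100$ prescribed pairs. Hence $r^2$ decreases by at most $r/50$, and $r$ by at most $1/50$. By Lemma \ref{lem:active}, $\Phi$ is multiplied by at least $\frac{24}{23}2^{-1/50}>1.02$.

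When this process stops, after $j$ steps, remove also the elements which lie in no active pair (unless $r=0$). This preserves $\mathcal Z$ and does not decrease $\delta$. Let $A'$ be the resulting set, and assume that $r>10^4$.

Let $L$ be spanned by the relations between active pairs, and let $n=\dim L$. Every element of $A'$ occurs in one of these relations, and hence in a member of any basis chosen among them. So $|A'|\le4n$. The functions on the active pairs which sum to zero over the pairs with any given sum form a space of dimension $n+r^2/2$. Thus there are at most $2n+r^2$ active pairs, and at most $h=400r+800n/r$ heavy elements.

Each active pair has a heavy element. We may therefore apply Lemma \ref{lem:bilinear} to the inclusion $0\subset L$, with $Z$ spanned by the differences of heavy elements. This gives
$$
\varepsilon2^{-r}\le\delta(A')\le\delta(L)\le2^{-n/2+3h}\le2^{-n/4+1200r},
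$$
so that $n=O_\varepsilon(r)$.
\end{proof}

\section{Frames}\label{sec:frames}

Throughout this section $A$ is a universal set, $k=|A|$ and $r=r(A)$. We assume that
\begin{equation}\label{eq:standing}
k\le\Gamma r\qquad\text{and}\qquad\delta(A)\ge2^{-t_0}k2^{-r},
\end{equation}
where $t_0$ is sufficiently large in terms of $\Gamma$. Implied constants may depend on $\Gamma$, but not on $t_0$. By \eqref{eq:x},
\begin{equation}\label{eq:2A}
|2A|\le(k^2+k-r^2)/2,
\end{equation}
and in particular $r\le k$.

A {\it frame} consists of a partition $A=A_1\cup\dots\cup A_s$, a subspace $L\subset L_A$, and a subspace $Z\subset E_L$ which contains the image of $e_a-e_{a'}$ whenever $a$ and $a'$ are in the same part. We put $f=k-s$. The {\it cost} of the frame is $\max\{\dim Z,\log_2(V(L)/k)\}$, and its {\it defect} is $r-f$. If both are at most $t$, and $t\ge t_0$, we call it a {\it $t$--frame}.

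Since $\dim E_L\le\dim Z+s-1$, we have $\dim L\ge f-\dim Z$. Lemma \ref{lem:bezout} then gives
\begin{equation}\label{eq:frame}
\delta(A)\le V(L)2^{\dim Z-f}.
\end{equation}
For a $t$--frame the right--hand side is at most $2^{3t}k2^{-r}$. Our aim is to find a $t$--frame with $t$ bounded.

Partitions whose parts lie in translates of small progressions give rise to frames, by the usual Cayley construction.

\begin{lemma}\label{lem:cayley}
Let $\phi:\Z^h\to G$ be a homomorphism, and let $Q\subset\R^h$ be a convex body, symmetric about $0$, whose integer points span $\R^h$. Suppose that each part $A_i$ of a partition of $A$ lies in a translate of $\phi(\Z^h\cap\theta_iQ)$, where $\theta_i\ge0$. Then this partition belongs to a frame with $\dim Z\le h$ and
$$
V(L)\le h!\Leb(Q)\Big(1+\sum_i\theta_i\Big)^h.
$$
\end{lemma}

\begin{proof}
Write each $a\in A_i$ as $x_i+\phi(u_a)$ with $u_a\in\Z^h\cap\theta_iQ$, and lift it to $(u_a,e_i)\in\Z^h\times\Z^s$. Let $L$ be the space of affine dependencies of the lifted points. As $A$ is universal, $L\subset L_A$. The differences within the parts span a space $Z$ of dimension at most $h$.

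The number $V(L)$ is the normalized volume of the convex hull of the lifted set, relative to the affine lattice it generates. This does not decrease when we add points. Adding the points $(u,e_1)$ with $u\in\Z^h\cap Q$ makes the dimension equal to $h+s-1$. So, after replacing $\theta_1$ by $\theta_1+1$, we have
$$
V(L)\le(h+s-1)!\Leb(Q)\int\Big(\sum_i\lambda_i\theta_i\Big)^hd\lambda
=h!\Leb(Q)\sum_{n_1+\dots+n_s=h}\ \prod_i\theta_i^{n_i},
$$
where the integral is over the standard simplex. The last sum is at most $(\sum_i\theta_i)^h$.
\end{proof}

\subsection{Merging parts}

Fix a frame and a set $H$ of indices. Let $\mathcal D_H$ be the set of differences $a-a'$, where $a$ and $a'$ either are in the same part or both belong to $\bigcup_{i\in H}A_i$. Two distinct indices $i,j$ are {\it $H$--linked} if $A_i-A_j$ meets $\mathcal D_H+\mathcal D_H+\mathcal D_H$. Let $U(H)$ be the set of indices which are $H$--linked to some other index. By {\it merging along $H$} we mean uniting the parts in each connected component of the graph of $H$--links. If this reduces the number of parts by $N$, then $|U(H)|\le2N$.

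\begin{lemma}\label{lem:merge}
Merging along $H$ gives a frame with spaces $L',Z'$ such that
$$
\dim Z'\le h:=\dim Z+|H|,\qquad V(L')\le(3N+1)^hV(L).
$$
If the original frame is a $t$--frame, then
\begin{equation}\label{eq:U}
f\le r+3t\qquad\text{and}\qquad|U(H)|\le2N\le28t+16|H|.
\end{equation}
\end{lemma}

\begin{proof}
Enlarge $Z$ by the differences of elements of $\bigcup_{i\in H}A_i$. The resulting space $Z_H$ has dimension at most $h$. Each of the $N$ edges of a spanning forest of the graph of links gives an affine dependency of $A$, of the form required in Lemma \ref{lem:bilinear} for the space $Z_H$. Let $L'$ be spanned by $L$ and these dependencies, and let $Z'$ be the image of $Z_H$. This is a frame, and Lemma \ref{lem:bilinear} gives the bound on $V(L')$.

For a $t$--frame, \eqref{eq:standing} and \eqref{eq:frame} give $f\le r+3t$. Applied to the new frame, together with the other bound in Lemma \ref{lem:bilinear}, they give
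$$
2^{-t-r}k\le2^tk\cdot2^{N/2+3h}\cdot2^{h-f-N}.
$$
Hence $N/2\le2t+4h+r-f\le7t+4|H|$.
\end{proof}

Put $J_0=U(\emptyset)$. We say that two pairs of indices $\{i,j\}$ and $\{u,v\}$ {\it collide} if they have no index in common and $A_i+A_j$ meets $A_u+A_v$. Here $i=j$ and $u=v$ are allowed. Two observations follow directly from the definitions.
\begin{enumerate}
\item[(O1)] If $j\ne j'$, and the sets $A_i+A_j$ and $A_i+A_{j'}$ meet each other or meet a common set $A_u+A_v$, then $j,j'\in J_0$.
\item[(O2)] If $\{i,j\}$ and $\{u,v\}$ collide and $i,u\in H$, then $j,v\in U(H)$.
\end{enumerate}
The bound \eqref{eq:U} forces collisions to be rare outside a small set of indices.

\begin{lemma}\label{lem:core}
There is an absolute constant $D$ with the following property. Given a $t$--frame and a set $J$ of indices, there are a set $I\supset J$ with $|I|=O(|J|+t)$ and, for each $i\notin I$, a set $X_i$ of at most $D$ indices, such that the following holds. If $\{i,j\}$ collides with $\{u,v\}$, where $i\notin I$ and $j\notin J_0\cup X_i$, then $u\notin I$ and $v\in J_0\cup X_u$.
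\end{lemma}

\begin{proof}
Let $p=1/2000$ and $D=2p^{-2}+4p^{-4}$. Start with the set $I$ of all indices. For $i\in I$, let $X(i)$ be the set of $j\notin J_0$ such that $\{i,j\}$ collides with some $\{u,v\}$ with $u\in I$. As long as some $i\in I\setminus J$ has $|X(i)|\le D$, put $X_i=X(i)$ and delete $i$ from $I$. In the situation of the statement, $u$ must have been deleted before $i$, and therefore $v\in J_0\cup X_u$.

It remains to bound the size of the final set $I$. Let $W=I\cup U(I)$, so that $|W|\le17|I|+28t$. Form $H\subset W$ by including each index independently with probability $p$.

Fix $i\in I\setminus J$. For each $j\in X(i)$ choose a pair $\{u,v\}$ as above. By (O1), different $j$ receive different pairs. By (O2), the indices $j,u,v$ lie in $W$, and $i\in U(H)$ as soon as $H$ contains one of the sets $\{j,u\}$, $\{j,v\}$. Among all these sets take a maximal disjoint family. Let $R$ be its size and $Y$ its union. Each $j\in X(i)$ has $j\in Y$ or $u,v\in Y$, so
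$$
D<|X(i)|\le2R+4R^2.
$$
Thus $R\ge p^{-2}$, and $i\in U(H)$ with probability at least $1-(1-p^2)^R\ge1/2$. Taking expectations in \eqref{eq:U}, we obtain
$$
\tfrac12|I\setminus J|\le28t+16p(17|I|+28t),
$$
and the bound on $|I|$ follows.
\end{proof}

With this notation, an ordered pair $(i,j)$ is {\it regular} if $i\ne j$, $i,j\notin I$ and $j\notin X_i$. We abbreviate $\Delta_{ij}=\Delta(A_i,A_j)$.

\begin{lemma}\label{lem:count}
Apply Lemma \ref{lem:core} to a $t$--frame and a nonempty set $J\supset J_0$ with $|J|=O(t)$. Let $B=\bigcup_{i\in I}A_i$, and let $C_1,C_2,\dots$ be the parts obtained by merging along $I$. Then
$$
\sum_l\big(|C_l+B|-|B|\big)+\sum_{(i,j)\text{ regular}}\Delta_{ij}=O(tk).
$$
\end{lemma}

\begin{proof}
Let $(i,j)$ be regular, and suppose that $A_i+A_j$ meets $A_u+A_v$ with $\{u,v\}\ne\{i,j\}$. By (O1) the two pairs collide. By Lemma \ref{lem:core}, $u\notin I$ and $(u,v)$ is not regular. Hence $A_i+A_j$ is disjoint from $A+B$, and from the sumsets of all regular pairs other than $(i,j)$ and $(j,i)$.

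Give $(i,j)$ the weight $|A_i|-\frac12+\frac12\Delta_{ij}$. The weights of $(i,j)$ and $(j,i)$ are positive and add up to $|A_i+A_j|$. Let $s_1=s-|I|$. Each $i\notin I$ is the first entry of at least $s_1-D-1$ regular pairs, so
$$
|2A|\ge|A+B|+s_1\Big(k-|B|-\frac{s_1}2\Big)-(D+1)k+\frac12\sum_{(i,j)\text{ regular}}\Delta_{ij}.
$$
Now $s_1k-s_1^2/2=(k^2-(k-s_1)^2)/2$, and $k-s_1=f+|I|\le r+O(t)$. Comparing with \eqref{eq:2A}, we get
$$
|A+B|-s_1|B|+\frac12\sum_{(i,j)\text{ regular}}\Delta_{ij}\le O(tk).
$$
Finally, $A+B$ is the disjoint union of the sets $C_l+B$, and by \eqref{eq:U} there are at least $s-O(t)$ of them.
\end{proof}

\subsection{Reducing the defect}

A frame with a large defect has many collisions. We show that a positive proportion of the defect can then be removed by merging along a small set.

\begin{lemma}\label{lem:defect}
If a $\sigma$--frame has defect exactly $\sigma$, then there is a set $H$ with $|H|=O(\sigma^{0.9})$ and $|U(H)|\gg\sigma$.
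\end{lemma}

\begin{proof}
We may assume that $|J_0|\le\sigma/(8\Gamma)$, since otherwise $H=\emptyset$ will do. Number the parts so that the indices of $J_0$ come first. For $j\notin J_0$ and $i\ne j$, put
$$
S_{ij}=\begin{cases}A_i+\min A_j,&i<j,\\ A_i+\max A_j,&i>j.\end{cases}
$$
When both $S_{ij}$ and $S_{ji}$ are defined they have exactly one common point, which we delete from one of them.

If two of these sets meet, then their pairs of indices collide. Indeed, by (O1), the only other possibility is that they are $S_{ij}$ and $S_{i'j}$ with $i,i'\in J_0$. But those are translates of $A_i$ and $A_{i'}$ by the same element.

Apply Lemma \ref{lem:core} with $J=\emptyset$, and discard the sets $S_{ij}$ with $i\notin I$ and $j\in X_i$. If two remaining sets $S_{ij}$ and $S_{uv}$ meet, then $i,u\in I$. By (O2), all four indices then lie in $W=I\cup U(I)$, and $|W|=O(\sigma)$. The cardinalities of the remaining sets add up to at least
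$$
(s-|J_0|-1-D)k-\frac{s^2}2=\frac{k^2-f^2}2-(|J_0|+1+D)k.
$$
Since $r^2-f^2\ge\sigma k/\Gamma$, inequality \eqref{eq:2A} shows that this exceeds $|2A|$ by at least $\sigma k/(4\Gamma)$.

Let $F_j$ be the set of points which lie in a remaining set $S_{ij}$, for some $i$, and also in another remaining set. Then $\sum_j|F_j|\ge\sigma k/(4\Gamma)$. Moreover $|F_j|\le k$, and $F_j$ is empty for $j\notin W$. Hence there are $\gg\sigma$ indices $j\in W$ with $|F_j|\gg k$.

Let $H_0$ be the set of indices $i$ with $|A_i|>k\sigma^{-0.9}$. Let $H$ be the union of $H_0$ and a random subset of $W$, with each index included independently with probability $p=\sigma^{-0.1}$. Fix $j$ with $|F_j|\gg k$. For each $z\in F_j$ choose two different remaining sets $S_{ij}$ and $S_{uv}$ containing it. By (O2), $j\in U(H)$ as soon as $H$ contains one of the sets $\{i,u\}\setminus H_0$, $\{i,v\}\setminus H_0$.

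If one of these sets is empty, then $j\in U(H)$ with certainty. Otherwise take a maximal disjoint family among them, with union $Y$. Each $z\in F_j$ has $i\in Y$ or $u,v\in Y$, and $Y$ is disjoint from $H_0$. Hence
$$
|F_j|\le(|Y|+|Y|^2)k\sigma^{-0.9}.
$$
The family thus has $\gg\sigma^{0.45}$ members, which is more than $p^{-2}$. So $j\in U(H)$ with probability at least $1/2$.

We have shown that $\E|U(H)\cap W|\gg\sigma$. Since $|W|=O(\sigma)$, it follows that $|U(H)|\gg\sigma$ with probability $\gg1$. As $\E|H|=O(\sigma^{0.9})$, Markov's inequality completes the proof.
\end{proof}

Merging increases the cost. The next lemma goes in the opposite direction: it lowers the cost and allows the defect to grow. We write $\tO(u)$ for a quantity bounded by $u(\log t)^{O(1)}$.

\begin{lemma}\label{lem:cost}
Suppose that $A$ has a $t$--frame. Then
\begin{enumerate}
\item[(i)] $A$ has a frame of cost $\tO(t^{0.95})$ and defect at most $O(t^{1.05})$;
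\item[(ii)] $A$ is covered by at most $k-r+2^{\tO(1)}$ translates of a progression of rank $\tO(1)$ and size $2^{\tO(1)}k$.
\end{enumerate}
\end{lemma}

Let $M$ be a large constant depending on $\Gamma$. We prove Lemma \ref{lem:cost} in two cases, according to whether or not some union of at most $Mt$ parts has at least $r/8$ elements.

\subsection{The case of small parts}

In this case the parts turn out to be close to arithmetic progressions with a common difference $\eta>0$. If $Y$ lies in a coset of $\Z\eta$, its {\it span} is the integer $n$ with $\max Y-\min Y=n\eta$.

\begin{lemma}\label{lem:cut}
Let $X$ lie in a coset of $\Z\eta$, with $\ell=|X|-1\ge1$ and span $n_0\le2\ell$. Every set $Y$ can be cut into at most $1+\Delta(X,Y)/\ell$ pieces, each in a coset of $\Z\eta$, whose spans add up to at most $6(|Y|+\Delta(X,Y))$.
\end{lemma}

\begin{proof}
Cut $Y$ according to cosets, and then at all gaps longer than $n_0\eta$. The sets $X+Y'$, for the different pieces $Y'$, are disjoint, and $|X+Y'|\ge|Y'|+\ell$. This bounds the number of pieces. It now suffices to show that a piece of span $n\ge1$ has $|X+Y'|-|X|\ge n/6$.

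If $n\le n_0$, then $X$ meets at least $|X|/(n_0/n+1)\ge n/4$ cosets of $\Z n\eta$. Therefore $|X+\{0,n\eta\}|\ge|X|+n/4$.

If $n>n_0$, select greedily points $y_0<\dots<y_u$ of $Y'$ with consecutive gaps longer than $n_0\eta$. These gaps are at most $2n_0\eta$, so $n\le(2u+1)n_0\le3un_0$. The sets $X+y_i$ are disjoint, and $u|X|\ge n/6$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cost}, first case]
Assume that every union of at most $Mt$ parts has fewer than $r/8$ elements. Then $t<r/8$, so $f\ge7r/8$. Put $\ell_i=|A_i|-1$ and $\ell(S)=\sum_{i\in S}\ell_i$. The $\ell_i$ add up to $f$. The implied constants in this case do not depend on $M$.

Apply Lemma \ref{lem:count} with $J=J_0\cup\{1\}$. Let $\mathcal I$ be the set of $i\notin I$ with $|A_i|\le2k/(Mt)$. At most $Mt$ indices are left out, so $\ell(\mathcal I)\ge3r/4$. Call $(i,j)\in\mathcal I^2$ {\it good} if it is regular and $\Delta_{ij}<\frac12\min\{\ell_i,\ell_j\}$. The sum of $\ell_i\ell_j$ over the other pairs in $\mathcal I^2$ is at most
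$$
\frac{2k}{Mt}\Big((D+1)k+2\sum_{(i,j)\text{ regular}}\Delta_{ij}\Big)=O(k^2/M).
$$
For large $M$ there is therefore an index $i_0$ such that the set $\mathcal G=\{j:(i_0,j)\text{ is good}\}$ has $\ell(\mathcal G)\ge r/2$.

Theorem \ref{thm:3k4} applies to $A_{i_0}$ and $A_j$ for every $j\in\mathcal G$. Since $\Delta_{i_0j}<\ell_{i_0}$, the set $A_{i_0}$ contains two consecutive terms of its progression. So the common difference $\eta$ does not depend on $j$, and each $A_j$ with $j\in\mathcal G$ can serve as $X$ in Lemma \ref{lem:cut}. Define
$$
\lambda(Y)=\min_{i\in\mathcal G}\Delta(A_i,Y)/\ell_i.
$$
Every set $Y$ can then be cut into at most $1+\lambda(Y)$ pieces of total span at most $6(|Y|+k\lambda(Y))$.

Let $J'$ be the set of $j$ with $\ell(\{i\in\mathcal G:j\in X_i\})\ge r/8$. Then $|J'|\le8D\Gamma$. If $j\notin I\cup J'$, the set of $i\in\mathcal G$ with $(i,j)$ regular has $\ell$--weight at least $r/4$. By averaging,
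$$
\sum_{j\notin I\cup J'}\lambda(A_j)\le\frac4r\sum_{(i,j)\text{ regular}}\Delta_{ij}=O(t).
$$
To deal with the other parts, apply Lemma \ref{lem:count} again with $J=I\cup J'$, obtaining sets $I'$ and $B'$. We have $|I'\cup U(I')|\le Mt$. So the indices $i\in\mathcal G$ outside this set have $\ell$--weight at least $r/4$, and their parts are unaffected by merging along $I'$. Since $\Delta(A_i,B')\le|A_i+B'|-|B'|$, averaging gives $\lambda(B')=O(t)$.

Now cut $B'$ and each $A_j$ with $j\notin I'$. We obtain a partition of $A$ into at most $s+O(t)\le k-r+O(t)$ pieces of total span $O(tk)$. This proves (ii). By Lemma \ref{lem:cayley} with $h=1$, the partition belongs to a frame of cost $O(\log t)$ and defect at most $O(t)$, which proves (i).
\end{proof}

\subsection{The case of large parts}

Here Lemma \ref{lem:count} provides a large subset $B$ with doubling $O(t)$. Theorem \ref{thm:sanders} then leads to a frame of very small cost, but with too many parts. We join them with the help of the next lemma. Its factor $\sqrt\kappa$ comes from the fact that $u$ elements produce about $u^2$ differences.

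Given a partition of $B$ and a set $Y\subset B$, join two elements of $B$ if they are in the same part or if their difference lies in $Y-Y$. We call the connected components the {\it classes}.

\begin{lemma}\label{lem:classes}
Let $|2B|\le\kappa|B|$, and let $B$ be partitioned into at most $2^\Lambda$ parts. There is a set $Y\subset B$ with $|Y|=O(\Lambda\sqrt\kappa)$ such that
\begin{enumerate}
\item[(i)] for each $z\in G$, at most $|B|/\sqrt\kappa$ pairs $(y,y+z)\in B^2$ have their entries in different classes;
\item[(ii)] at least half of $B$ lies in classes with more than $|B|/(24\kappa)$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi\ge0$ be the average over $a\in B$ of $\log_2(|B|/n_a)$, where $n_a$ is the size of the class of $a$. For $Y=\emptyset$ we have $\Psi\le\Lambda$. It suffices to show that, whenever (i) or (ii) fails, we can add at most $m$ elements to $Y$, for some $m\ge1$, and decrease $\Psi$ by $\gg m/\sqrt\kappa$. Note that $n_a$ at least doubles when $a$ is joined to an element $a'$ of another class with $n_{a'}\ge n_a$.

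If (i) fails for $z$, add two elements with difference $z$. Then $n_a$ at least doubles for $|B|/(2\sqrt\kappa)$ or more elements $a$, as required.

Suppose that (i) holds and (ii) fails. Let $\nu=\lfloor|B|/(24\kappa)\rfloor$, and let $B_1$ be the union of the classes of size at most $\nu$. Then $|B_1|>|B|/2$, so $\nu\ge1$ and $\nu\ge|B|/(48\kappa)$. For each $z\in2B$, list the elements $a\in B_1$ with $z-a\in B_1$ in nondecreasing order of $n_a$. Suppose that $a$ is not among the last $3\nu$, and put $y=z-a$. Among the last $3\nu$ we can choose $\nu$ elements $a'$ which lie neither in the class of $a$ nor in that of $y$. For each of them, record the triple $(a,y,y')$ with $y'=z-a'$. The number of recorded triples is at least
$$
\nu\big(|B|^2/4-3\nu\kappa|B|\big)\gg|B|^3/\kappa.
$$
If $(a,y,y')$ is recorded and $y,y'$ are added to $Y$, then $n_a$ at least doubles, because $a-a'=y'-y$.

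Let $u=\lfloor\sqrt\kappa\rfloor$, and choose $y_1,\dots,y_u,y'_1,\dots,y'_u$ independently and uniformly in $B$. Let $N_a$ count the pairs $(i,j)$ for which $(a,y_i,y'_j)$ is recorded. Each $(a,y)$ extends to at most $|B|/\kappa$ recorded triples. By (i), each $(a,y')$ extends to at most $|B|/\sqrt\kappa$ of them, since $y$ and $y+(a-y')$ must lie in different classes. Therefore
$$
\E N_a^2\le\Big(1+\frac u\kappa+\frac u{\sqrt\kappa}+\frac{u^2}\kappa\Big)\E N_a\le4\,\E N_a.
$$
By the Cauchy--Schwarz inequality, $N_a>0$ with probability at least $\E N_a/4$. Since $\sum_a\E N_a\gg|B|$, some choice of the $2u$ elements decreases $\Psi$ by $\gg1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cost}, second case]
Assume that some union of at most $Mt$ parts has at least $r/8$ elements. Apply Lemma \ref{lem:count} with $J$ consisting of their indices and $J_0$. Then $|B|\gg k$, and $B$ lies in one of the sets $C_l$. There are at most $s\le k-r+t$ of these sets. Write $|C_l+B|=(1+\alpha_l)|B|$. There is a number $\kappa$, with $t\le\kappa=O(t)$, such that
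$$
1+\sum_l\alpha_l\le\kappa,\qquad\text{and in particular}\qquad|2B|\le\kappa|B|.
$$
Put $\Per(\alpha)=\{z\in G:|(B+z)\setminus B|\le\alpha|B|\}$. We have $\Per(\alpha)+\Per(\alpha')\subset\Per(\alpha+\alpha')$, as well as
$$
\Per(1/2)\subset B-B,\qquad C_l-C_l\subset\Per(\alpha_l).
$$

{\it Step 1: a progression.} Let $Q_0\subset2B-2B$ and $\Lambda=\tO(1)$ be given by Theorem \ref{thm:sanders}, and put $q=\lceil\Lambda+6\log_2\kappa\rceil+1$. As in Chang's covering argument \cite{C02}, choose $z_1,\dots,z_u\in\Per(1/(2q))$, with $u\le q$ as large as possible, so that the translates of $Q_0$ by their $2^u$ subset sums are disjoint. These translates lie in $3B-3B$, so $2^u|Q_0|\le\kappa^6|B|$. Hence $u<q$, and maximality gives
$$
\Per(1/(2q))\subset Q_1:=Q_0-Q_0+\sum_{i=1}^u\{-z_i,0,z_i\}.
$$
The progression $Q_1$ has rank $\tO(1)$ and size $2^{\tO(1)}k$.

If $\alpha_l\le1/(2q)$, then $C_l$ lies in one translate of $Q_1$. There are at most $2q\kappa$ other sets $C_l$. For each of them, the Pl\"unnecke--Ruzsa inequality with $X=B\cup C_l$ gives $|C_l+Q_0|\le(2\kappa)^5|B|$. By Ruzsa's covering lemma, we can cut it into $2^{\tO(1)}$ pieces, each in a translate of $Q_1$. The resulting partition of $A$ has at most $s+2^{\tO(1)}$ parts, and this proves (ii).

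{\it Step 2: a frame of small cost.} Write $Q_1=\phi(\Z^h\cap Q)$, where $Q$ is a symmetric box, $h=\tO(1)$ and $h!\Leb(Q)\le2^{\tO(1)}k$. We use a projection argument of the kind found in Bilu \cite{B99}. If $\ker\phi$ has a nonzero point in $3Q$, then it has a primitive one, since $G$ is torsion--free. Project $\Z^h$ and $Q$ along that point. This lowers $h$ by one, and by the projection formula it multiplies $h!\Leb(Q)$ by at most $3$. After at most $h$ such steps we have
$$
Q_1\subset\phi(\Z^h\cap Q),\qquad\ker\phi\cap3Q=\{0\},\qquad h!\Leb(Q)\le2^{\tO(1)}k,
$$
and the integer points of $Q$ still span $\R^h$.

Let $z\in\Per(\alpha)$ with $0<\alpha\le1/(2q)$, and let $n=\lfloor1/(2q\alpha)\rfloor$. For $1\le j\le n$ we can write $jz=\phi(w_j)$ with $w_j\in\Z^h\cap Q$. Then $w_j+w_1-w_{j+1}\in\ker\phi\cap3Q$ for $j<n$. Hence $w_n=nw_1$, and $w_1\in4q\alpha Q$.

We may thus apply Lemma \ref{lem:cayley} to the partition of Step 1. We take $\theta=4q\alpha_l$ for the sets $C_l$ with $\alpha_l\le1/(2q)$, and $\theta=1$ for the other parts. The $\theta$'s add up to at most $2^{\tO(1)}$. We obtain a frame of cost $\tO(1)$ and defect at most $2^{\tO(1)}$, in which $B$ meets at most $2^{\tO(1)}$ parts.

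{\it Step 3: two mergers.} Apply Lemma \ref{lem:classes} to the partition induced on $B$, and merge along the set of the $\tO(\sqrt t)$ indices whose parts meet $Y$. Each class is now contained in a part. Let $B_0$ be the union of the $\lceil t^{0.95}\rceil$ largest classes, or all of $B$ if there are fewer. By Lemma \ref{lem:classes}(ii), $|B_0|\gg t^{-0.05}|B|$. Merge again, along the set of indices whose parts meet $B_0$. In both mergers $N\le2^{\tO(1)}$, by \eqref{eq:U}. So Lemma \ref{lem:merge} shows that the final frame has cost $\tO(t^{0.95})$.

It remains to count its parts. Suppose that $\alpha_l\le1/2$ and $z\in C_l-C_l$. There are at least $|B|/2$ pairs $(y,y+z)\in B^2$, and by Lemma \ref{lem:classes}(i) one of them lies within a class. Hence $C_l$ is contained in one part of the final frame.

Suppose that $\alpha_l>1/2$. Elements $a\in C_l$ from different final parts give disjoint subsets $a+B_0$ of $C_l+B$. So $C_l$ meets at most $3\alpha_l|B|/|B_0|=O(\alpha_lt^{0.05})$ parts.

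Altogether there are at most $s+O(t^{1.05})$ parts, which proves (i).
\end{proof}

\section{Proof of main result}\label{sec:proof}

We first combine the two operations of Section \ref{sec:frames}.

\begin{lemma}\label{lem:descent}
A universal set satisfying \eqref{eq:standing}, with $t_0$ sufficiently large in terms of $\Gamma$, has a $t_0^2$--frame.
\end{lemma}

\begin{proof}
The partition into singletons, with $L=0$ and $Z=0$, is a $t$--frame for some $t$. It therefore suffices to turn a $t$--frame with $t\ge t_0^2$ into a $t^{0.96}$--frame.

Start from the frame given by Lemma \ref{lem:cost}(i). While its defect $\sigma$ exceeds $t^{0.96}$ and its cost is at most $t^{0.96}$, merge along the set $H$ given by Lemma \ref{lem:defect}. Each merger removes a fixed proportion of the defect, so there are $O(\log t)$ of them. Each adds $O(\sigma^{0.9})=O(t^{0.945})$ to $\dim Z$, which thus remains $\tO(t^{0.95})$. Each has $N=O(t^{1.05})$ by \eqref{eq:U}, and so adds $\tO(t^{0.95})$ to $\log_2V(L)$ by Lemma \ref{lem:merge}.

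The cost is therefore always $\tO(t^{0.95})$, which is less than $t^{0.96}$. So the process ends with defect at most $t^{0.96}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that there is an absolute constant $C_0$ such that every set $A$ satisfies
\begin{equation}\label{eq:key}
\delta(A)\le C_0\,g(r(A)).
\end{equation}
We may assume that $\Phi(A)\ge1$. Let $A'$ be given by Lemma \ref{lem:reduction} with $\varepsilon=1$. It is enough to bound $\Phi(A')$. If $r(A')\le10^4$, then $\Phi(A')\le1/g(10^4)$. Otherwise the universal copy of $A'$ satisfies \eqref{eq:standing} with absolute constants $\Gamma$ and $t_0$. Lemma \ref{lem:descent} and \eqref{eq:frame} then give $\Phi(A')\le2^{3t_0^2}\Gamma$. This proves \eqref{eq:key}.

Now let $A$ be as in the theorem, and put $\rho=k-c$ and $\mu=\mu(k,T)$. By \eqref{eq:T} and \eqref{eq:x},
$$
x(A)=\binom\rho2-b+d-1\ge\binom{\rho-1}2,
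$$
so $r(A)\ge\rho-2$. Also $2^{k-1}g(\rho-2)=2^{c+1}\rho\le8\mu$. Hence \eqref{eq:blich} gives
\begin{equation}\label{eq:last}
\vol(A)-d\le8\,\Phi(A)\,\frac{g(r(A))}{g(\rho-2)}\,2^{-d}\mu\le8C_0\,2^{-d}\mu.
\end{equation}
This is the first statement.

Suppose now that $\vol(A)-d\ge\varepsilon2^{-d}\mu$. By \eqref{eq:last}, we have $\Phi(A)\ge\varepsilon/8$ and $g(r(A))\gg_\varepsilon g(\rho-2)$. The latter gives $r(A)=\rho+O_\varepsilon(1)$. Take $A'$ and $j$ from Lemma \ref{lem:reduction}. As $\Phi(A')\le C_0$, we have $j=O_\varepsilon(1)$, and so $r(A')=\rho+O_\varepsilon(1)$.

If $r(A')\le10^4$, then $k=c+O_\varepsilon(1)$, and we cover $A$ by single points. Otherwise the universal copy of $A'$ satisfies \eqref{eq:standing} with $\Gamma,t_0=O_\varepsilon(1)$. By Lemmas \ref{lem:descent} and \ref{lem:cost}(ii), it is covered by $|A'|-\rho+O_\varepsilon(1)$ translates of a progression of rank $O_\varepsilon(1)$ and size $O_\varepsilon(\rho)$. The same holds for its homomorphic image $A'$. Using one more translate for each element of $A\setminus A'$, we cover $A$ by $k-\rho+O_\varepsilon(1)=c+O_\varepsilon(1)$ translates.
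\end{proof}

\section{Final Remarks}\label{sec:final}

Freiman, Serra and Spiegel \cite{FSS} considered the largest volume of a set with prescribed cardinality, doubling and dimension. They write
$$
T=(d+c')k-\binom{d+c'+1}2+d+b'+1,\qquad c'\ge1,\quad0\le b'\le k-d-c'-1.
$$
In these terms $x(A)=\binom{k-d-c'}2-b'$, and \eqref{eq:key} gives $\vol(A)\le O(2^{c'}(k-d-c'))+d$. On the other hand, adding $d-1$ independent points to the $1$--dimensional examples of \cite{F14,FS} gives sets of volume $2^{c'-1}(k-d-c'+b'+1)+d$. So the largest volume is determined up to an absolute constant factor in each dimension separately.

The number $V(L_A)$ is the degree of the projective toric variety attached to $A^*$, and $|2A|$ is the value of its Hilbert function at $2$. From this point of view, Conjecture \ref{conj} is a toric relative of the conjectures of Eisenbud, Green and Harris \cite{EGH} on the degrees of intersections of many quadrics.

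The constant $C$ is effective but very large, and we have not computed it. Our descent stops when $t$ reaches a fixed size, so it yields no sharp estimate for sets with bounded doubling. Such sets cannot be avoided in a proof of the exact formula. Indeed, let $A$ be $1$--dimensional with $\min A=0$, and add to it the point $2\max A$. This increases both $k$ and $c$ by one, and it doubles both $\vol(A)-1$ and $\mu$ (see \cite{FS}). A $1$--dimensional counterexample for one value of $c$ would therefore give counterexamples for all larger values.

\end{document}
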